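\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\Pf}{\operatorname{Pf}}
\def\L{{\mathcal L}}
\def\T{{\mathcal T}}
\def\SS{{\mathcal S}}
\def\F{{\mathcal F}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{open}[thm]{Open Problem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\begin{document}

\title{Tutte matrices, augmenting paths and parallel derandomization through odd cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a shortest augmenting path for a matching in an arbitrary graph can be found in deterministic $NC^2$. So can a perfect matching lighter than a given one, if one exists, even for weights written in binary. It follows that testing whether a graph has a unique perfect matching is in $NC^2$, which answers a question of Lov\'asz from the 1980s. It also follows that a maximum matching in an arbitrary graph, and hence the rank of its symbolic Tutte matrix, can be computed deterministically in time $O(n^{3/4}\log^3 n)$ with polynomially many processors. As far as we know, no polynomially sublinear bound was available for general graphs.

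The main tool is a structural consequence of Edmonds' duality theorem. An optimal alternating path has a decomposition of logarithmic depth into pieces, each of which has at most ten endpoints and is itself optimal for those endpoints. The dual solution appears only in the analysis. Whether maximum matching in general graphs is in $NC$ remains open.
\end{abstract}

\section{Introduction}

This paper gives a deterministic parallel algorithm with three readings. It partially derandomizes Lov\'asz's parallel identity test for a classical family of symbolic matrices. It performs the basic step of Edmonds' matching algorithm in polylogarithmic time. And it recognizes the graphs that have exactly one perfect matching. We discuss these in turn.

Graphs are undirected and simple unless stated otherwise, and $n$ is the number of vertices. All our algorithms are deterministic and use polynomially many processors. As usual, $NC^2$ refers to uniform circuits of polynomial size and depth $O(\log^2 N)$ on inputs of length $N$.

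\subsection{Polynomial identity testing in parallel}

Edmonds~\cite{Edm67} asked how to compute the rank of a matrix of linear forms, and Lov\'asz~\cite{Lov79} observed that a random substitution does so with high probability. Removing the randomness is the polynomial identity testing problem. One line of attack treats matrices with special structure.

Raz and Wigderson~\cite{RW19} do this for matrices with rows $B_i{\bf x}$, where the $B_i$ are skew-symmetric of rank two. They also recall a second problem defined by the same data, the rank of $\sum_i x_iB_i$, which Lov\'asz~\cite{Lov80} solved by matroid parity. The prototype of the second problem is the {\em Tutte matrix} of a graph $G=(V,E)$,
$$
\sum_{uv\in E}x_{uv}\,({\bf e}_u{\bf e}_v^t-{\bf e}_v{\bf e}_u^t).
$$
Its rank is twice the size of a maximum matching.

These results recover the polynomial running time of the randomized test, but not its parallelism. The test is a single rank computation, and it leads to randomized $NC$ algorithms for finding a maximum matching~\cite{KUW86,MVV87}.

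\begin{open}\label{open}
Can the rank of the Tutte matrix be computed in $NC$?
\end{open}

For bipartite graphs, Chatterjee, Ghosh, Gurjar, Raj and Thierauf~\cite{CGGRT} recently showed that it can; see also~\cite{KS26}. For general graphs, Svensson and Tarnawski~\cite{ST17}, building on~\cite{FGT16}, achieve polylogarithmic time with quasi-polynomially many processors. With polynomially many processors, we know of no earlier deterministic algorithm for general graphs that runs in time $n^{1-\delta}$ for a constant $\delta>0$. For bipartite graphs such an algorithm goes back to~\cite{GPV93}.

\begin{thm}\label{sublinear}
A maximum matching in an arbitrary graph can be found deterministically in time $O(n^{3/4}\log^3 n)$ with polynomially many processors.
\end{thm}

We do not settle Open Problem~\ref{open}, and our method does not cover arbitrary skew-symmetric matrices of rank two. What we put in $NC$ is the step from one matching to a better one.

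\subsection{Augmenting paths}

Let $M$ be a matching. A vertex is {\em exposed} if $M$ does not cover it. A path or cycle is {\em alternating} if its edges lie alternately in and outside $M$. An {\em augmenting path} is an alternating path between two exposed vertices. One exists exactly when $M$ is not maximum.

In a bipartite graph, augmenting paths are paths in a directed graph, so repeated squaring finds them. In a general graph this fails for two reasons. Concatenating alternating paths may give a walk that repeats a vertex and cannot be shortcut. Also, a subpath of a shortest alternating path need not be shortest. Edmonds' algorithm~\cite{Edm65a} handles this by contracting blossoms, which may be nested to linear depth. Our main result avoids the contractions.

\begin{thm}\label{main}
There is an $NC^2$ algorithm whose input is a graph $G$, a perfect matching $M$ of $G$, and integer edge weights in binary, and which behaves as follows.
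\begin{enumerate}
\item If $M$ is not of minimum weight, it outputs a lighter perfect matching.
\item Otherwise, for every two vertices $s,t$, it outputs a minimum weight perfect matching of $G-s-t$, or reports that $G-s-t$ has no perfect matching.
\end{enumerate}
\end{thm}

The algorithms of~\cite{KUW86,MVV87,ST17} require polynomially bounded weights. For binary weights we do not know of an earlier randomized $NC$ algorithm either.

\begin{cor}\label{augment}
Given a graph and a matching $M$, one can in $NC^2$ find a shortest augmenting path, or, if $M$ is maximum, find the Gallai--Edmonds decomposition.
\end{cor}

In terms of symbolic matrices, a matching is a $0/1$ substitution into the Tutte matrix. The corollary either raises the rank of this substitution or certifies that it is already the generic rank.

\subsection{Unique perfect matchings}

Lov\'asz asked whether one can test in $NC$ if a graph has a unique perfect matching, that is, if the Pfaffian of its Tutte matrix is a single nonzero monomial. Kozen, Vazirani and Vazirani~\cite{KVV85} solved the bipartite case. If uniqueness is promised, the matching can be found in $NC$ in any graph~\cite{RV89}. Verifying the promise in general graphs has remained open; see~\cite{HMT06,Ngu20}.

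\begin{thm}\label{unique}
Deciding whether a graph has a unique perfect matching, and finding the matching if so, is in $NC^2$.
\end{thm}

\subsection{Related works and applications}

Theorem~\ref{main} also applies to path problems whose polynomial algorithms go through weighted matching.

\begin{cor}\label{paths}
The following are in $NC^2$ for undirected graphs with integer weights in binary.
\begin{enumerate}
\item Detecting a negative cycle and, if there is none, finding a shortest $s$--$t$ path.
\item For nonnegative weights, finding a shortest simple $s$--$t$ path with an odd, or with an even, number of edges.
\end{enumerate}
\end{cor}

Combining it with~\cite{CGGRT}, which we use nowhere else, gives the following.

\begin{cor}\label{oddcycles}
Fix $a>0$. A maximum matching can be found in $NC$ in graphs that have at most $(\log n)^a$ vertex-disjoint odd cycles.
\end{cor}

The closest earlier result in spirit is that of Ventura and Eisenbrand~\cite{VE03}: optimality of a given perfect matching can be tested by a linear program of polynomial size. Laminar families of tight odd cuts are central to the parallel algorithms of~\cite{ST17,AV20}. Balancing a tree in order to evaluate it in parallel is an old idea~\cite{Bre74}. The new ingredient here is Lemma~\ref{mainlem}, together with the resulting dynamic program over bounded sets of endpoints.

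The deduction of Theorem~\ref{sublinear} from Theorem~\ref{main} combines several known ideas. It follows the phases of Hopcroft and Karp~\cite{HK73}. It describes shortest augmenting paths by bridges, as Micali and Vazirani do~\cite{MV80}, and obtains the description from dual variables, as Gabow does~\cite{Gab17}. It uses the two-token method of Perl and Shiloach~\cite{PS78}, and path counting as in~\cite{Coh95,LPP15}. Deterministic approximation schemes for general matching with polynomial dependence on the accuracy are known in streaming and distributed models~\cite{FMU22}.

\subsection{Organization of this paper}

Section~\ref{sec:def} introduces critical cycles, the objects our algorithm finds. Section~\ref{sec:prop} decomposes them, and Section~\ref{sec:alg} gives the algorithm and proves Theorem~\ref{main}. Section~\ref{sec:app} derives Theorem~\ref{unique} and the corollaries. Theorem~\ref{sublinear} is proved in Sections~\ref{sec:short} and~\ref{sec:many}, which rely on the earlier sections only through Theorem~\ref{main} and Corollary~\ref{augment}.

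\section{Terminals, costs, and critical cycles}\label{sec:def}

Fix a graph $G=(V,E)$ with edges $e_1,\dots,e_m$, a perfect matching $M$, and integer weights $w$. We write $\sd$ for symmetric difference, and $\delta(S)$ for the set of edges with exactly one end in $S$.

Call $Q\subseteq E$ {\em admissible} if $M\sd Q$ is a matching. Its set of {\em terminals} $T(Q)$ consists of the vertices not covered by $M\sd Q$. Its {\em type} is the pair $(T(Q),|Q\setminus M|)$.

To break ties, put $\hat w(e_i)=2^mw(e_i)-2^{i-1}$ for $e_i\in M$, and $\hat w(e_i)=2^mw(e_i)+2^{i-1}$ otherwise. The {\em cost} of $Q$ is
$$
c(Q):=\hat w(M\sd Q)-\hat w(M)=2^m\big(w(M\sd Q)-w(M)\big)+\sum_{e_i\in Q}2^{i-1}.
$$
The cost is additive over disjoint unions. The last sum is smaller than $2^m$ and determines $Q$. Hence distinct sets have distinct costs, and $w(M\sd Q)<w(M\sd Q')$ implies $c(Q)<c(Q')$. Moreover, $c(Q)<0$ if and only if $M\sd Q$ is lighter than $M$.

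An admissible set is {\em best} if it is the cheapest admissible set of its type. Each type has at most one best set.

\begin{defin}
Let $G^+$ be either $G$, or $G$ with one new edge $e_0$, possibly parallel to an old edge. Let $C$ be an alternating cycle of $G^+$, containing $e_0$ if $e_0$ is present. We call $C$ {\em critical} if there are a real number $\lambda$ and real weights $w^+$ on $G^+$ such that
\begin{enumerate}
\item $w^+=\hat w$ on $M$, and $w^+=\hat w+\lambda$ on $E\setminus M$;
\item both $M$ and $M\sd C$ are perfect matchings of $G^+$ of minimum $w^+$-weight.
\end{enumerate}
\end{defin}

If $e_0$ is absent, $\{e_0\}$ is read as the empty set. Everything Theorem~\ref{main} asks for comes from a critical cycle.

\begin{lem}\label{critical}
{\rm (a)} If $M$ is not of minimum $w$-weight, then $G$ has a critical cycle $C$ with $c(C)<0$.

{\rm (b)} Suppose $M$ has minimum $w$-weight, and let $Q$ be the cheapest admissible set with $T(Q)=\{s,t\}$. Then $Q\cup\{e_0\}$ is a critical cycle, where $e_0$ is a new edge $st$.
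\end{lem}

\begin{proof}
(a) Some alternating cycle has negative cost. Choose an alternating cycle $C$ minimizing $c(C)/|C\setminus M|$, and let $-\lambda$ be this minimum. Switching $M$ along an alternating cycle $C'$ changes its $w^+$-weight by $c(C')+\lambda|C'\setminus M|\ge0$, with equality for $C'=C$. Every perfect matching arises from $M$ by switching along disjoint alternating cycles, so $C$ is critical.

(b) The set $Q$ consists of an alternating $s$--$t$ path and possibly some alternating cycles. Every alternating cycle has positive cost, so by minimality there are none. Take $\lambda=0$ and $w^+(e_0)=-c(Q)$. Then $M$ is the lightest perfect matching avoiding $e_0$, and $(M\sd Q)\cup\{e_0\}$ is the lightest one containing $e_0$. The two have equal weight.
\end{proof}

\section{Properties of critical cycles}\label{sec:prop}

Fix a critical cycle $C$, together with $G^+$ and $w^+$. We use the following form of Edmonds' duality theorem.

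\begin{thm}[{\bf Edmonds~\cite{Edm65b}}; see {\cite[Chapters 25--26]{Sch03}}]\label{dual}
Consider a graph with real edge weights $w^+$, possibly with parallel edges, that has a perfect matching. There are a laminar family $\L$ of vertex sets of odd size, containing all singletons, and real numbers $y_S$ for $S\in\L$, positive when $|S|>1$, such that
\begin{equation}\label{feasible}
\sum_{S\in\L:\ e\in\delta(S)}y_S\le w^+(e)\qquad\text{for every edge } e.
\end{equation}
Moreover, every minimum weight perfect matching uses only edges for which \eqref{feasible} is an equality, and has exactly one edge in $\delta(S)$ for each $S\in\L$.
\end{thm}

Apply this to $G^+$. For $S\in\L$, each of $M$ and $M\sd C$ has one edge in $\delta(S)$. If it is the same edge, then $C\cap\delta(S)=\emptyset$. Otherwise $C\cap\delta(S)=\{m_S,n_S\}$ with $m_S\in M$ and $n_S\notin M$. In this case we say that $S$ {\em cuts} $C$.

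\subsection{Main technical lemma}

Call $Q\subseteq C\setminus\{e_0\}$ {\em closed} if $n_S\in Q$ implies $m_S\in Q$, for every $S\in\L$ that cuts $C$. An arbitrary part of $C$ need not be optimal in any sense, but a closed part is.

\begin{lem}\label{mainlem}
Every closed set is admissible and best.
\end{lem}

\begin{proof}
Let $Q$ be closed and put $N=M\sd Q$. We claim that
\begin{equation}\label{atmostone}
|N\cap\delta(S)|\le1\qquad\text{for all }S\in\L.
\end{equation}
If $S$ does not cut $C$, then $N\cap\delta(S)=M\cap\delta(S)$. If it does, then $N\cap\delta(S)\subseteq\{m_S,n_S\}$. Having both edges in $N$ would mean $n_S\in Q$ and $m_S\notin Q$, which closedness forbids. This proves \eqref{atmostone}. Applied to singletons, it shows that $N$ is a matching.

Let $Q'$ be admissible and of the same type as $Q$, and put $N'=M\sd Q'$. Then $N$ and $N'$ cover the same vertices. So $|N'\cap\delta(S)|=|N\cap\delta(S)|$ for singletons $S$, and the two numbers have the same parity for every $S$. By \eqref{atmostone}, $|N'\cap\delta(S)|\ge|N\cap\delta(S)|$ for all $S\in\L$.

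Every edge of $N$ lies in $M$ or in $M\sd C$, so it satisfies \eqref{feasible} with equality. Since $y_S>0$ for $|S|>1$,
$$
w^+(N')\ge\sum_{S\in\L}y_S|N'\cap\delta(S)|\ge\sum_{S\in\L}y_S|N\cap\delta(S)|=w^+(N).
$$
Finally, $N$ and $N'$ have equally many edges outside $M$. Hence $w^+(N')-w^+(N)=c(Q')-c(Q)$, and so $c(Q')\ge c(Q)$.
\end{proof}

\subsection{Closed sets with few terminals}

Assume for the rest of this section that $|C|\ge4$. Draw a convex polygon whose {\em corners} are the edges of $C$, in cyclic order. For each $S$ that cuts $C$, join the corners $m_S$ and $n_S$ by a segment.

No two of these segments cross. Indeed, the vertices of $C$ that lie in $S$ form one of the two arcs of $C$ between $m_S$ and $n_S$. If the segments of $S$ and $S'$ crossed, then $S\cap S'$, $S\setminus S'$ and $S'\setminus S$ would all be nonempty, contrary to laminarity.

Extend the segments to a triangulation of the polygon. Its $|C|-2<n$ triangles are the nodes of a tree of maximum degree at most three, in which two triangles are adjacent if they share a diagonal.

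Let $\T$ be a subtree. A {\em boundary diagonal} of $\T$ is a diagonal with exactly one of its two triangles in $\T$. Let $U(\T)$ be the set of corners of the triangles in $\T$, and let $B(\T)$ be the set of ends of its boundary diagonals. Define
$$
Q(\T):=U(\T)\setminus\big((B(\T)\setminus M)\cup\{e_0\}\big).
$$
Thus we keep the boundary corners that are matching edges and drop the others. For the whole tree, $Q(\T)=C\setminus\{e_0\}$. We call $\T$ a {\em piece} if it has at most two boundary diagonals.

\begin{lem}\label{piece}
If $\T$ is a piece, then $Q(\T)$ is closed and has at most ten terminals.
\end{lem}

\begin{proof}
The triangles at a corner $e$ form a path in the tree, and consecutive ones share a diagonal ending at $e$. So if $e\in U(\T)\setminus B(\T)$, all these triangles lie in $\T$. Consequently
\begin{equation}\label{inner}
\text{every corner joined to some $e\in U(\T)\setminus B(\T)$ by a side or diagonal is in }U(\T).
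\end{equation}
If $n_S\in Q(\T)$, then $n_S\in U(\T)\setminus B(\T)$, and so $m_S\in U(\T)$. As $m_S\in M$, we get $m_S\in Q(\T)$. Thus $Q(\T)$ is closed.

Let $v$ be a terminal. Then $v$ lies on $C$, its matching edge $e$ is in $Q(\T)$, and its other edge $e'$ on $C$ is not. The corners $e,e'$ are joined by a side. If $e\notin B(\T)$, then $e'\in U(\T)$ by \eqref{inner}, and hence $e'\in B(\T)\cup\{e_0\}$. In either case $v$ is an end of one of the at most five edges in $B(\T)\cup\{e_0\}$.
\end{proof}

\subsection{Splitting a piece}

\begin{lem}\label{split}
Let $\Delta$ be a triangle of a subtree $\T$, and let $\T_1,\dots,\T_j$, with $0\le j\le3$, be the components of $\T-\Delta$. Then
$$
Q(\T)=Q(\T_1)\sd\cdots\sd Q(\T_j)\sd F
$$
for some $F\subseteq E$ with $|F|\le3$.
\end{lem}

\begin{proof}
Let $e\in U(\T)$ not be a corner of $\Delta$. The triangles of $\T$ at $e$ form a connected set avoiding $\Delta$, so $e\in U(\T_i)$ for exactly one $i$. The only boundary diagonal of $\T_i$ that is not one of $\T$ is a side of $\Delta$. Hence $e\in B(\T_i)$ if and only if $e\in B(\T)$. So the discrepancy $F$ consists of corners of $\Delta$, and it does not contain $e_0$.
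\end{proof}

By {\em splitting} a piece we mean removing a triangle so that all remaining components are pieces. The next lemma is standard.

\begin{lem}\label{balance}
A piece with $s$ triangles can be reduced to nothing by recursive splitting of depth at most $2\lfloor\log_2s\rfloor+2$.
\end{lem}

\begin{proof}
It suffices to reach pieces of size at most $s/2$ within two levels. Let $\Delta_0$ be a centroid of $\T$, so that all components of $\T-\Delta_0$ have size at most $s/2$. If $\T$ has at most one boundary diagonal, split at $\Delta_0$.

Otherwise, let $\Delta_1,\Delta_2\in\T$ be the triangles at the two boundary diagonals. Remove the triangle of the $\Delta_1$--$\Delta_2$ path that is nearest to $\Delta_0$. No component contains both $\Delta_1$ and $\Delta_2$, so all components are pieces. Those not containing $\Delta_0$ have size at most $s/2$. A component containing $\Delta_0$ contains neither $\Delta_1$ nor $\Delta_2$. It therefore has one boundary diagonal, and the first case applies to it.
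\end{proof}

\section{An algorithm for critical cycles}\label{sec:alg}

\subsection{Description of the algorithm}

The algorithm keeps a table with one cell for each type $(T,k)$, where $|T|\le10$ and $0\le k\le n/2$. A cell is either blank or stores an admissible set of its type.

\begin{enumerate}
\item Store $\emptyset$ in the cell $(\emptyset,0)$. Leave all other cells blank.
\item {\bf Repeat} $2\lfloor\log_2n\rfloor+2$ times:
\begin{enumerate}
\item In parallel, form the candidates $Q_1\sd Q_2\sd Q_3\sd F$, for all stored sets $Q_1,Q_2,Q_3$, not necessarily distinct, and all $F\subseteq E$ with $|F|\le3$.
\item Discard the candidates that are not admissible or have more than ten terminals.
\item In each cell, store the cheapest remaining candidate of that type, if there is one.
\end{enumerate}
\item {\bf If} a stored set $Q$ has $T(Q)=\emptyset$ and $c(Q)<0$, {\bf return} $M\sd Q$.
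\item {\bf Otherwise}, for each pair $s,t$, {\bf return} $M\sd Q$ for the cheapest stored $Q$ with $T(Q)=\{s,t\}$, or ``none'' if no such set is stored.
\end{enumerate}

\subsection{Analysis}

\begin{lem}\label{found}
After Step 2, the table contains $C\setminus\{e_0\}$ for every critical cycle $C$.
\end{lem}

\begin{proof}
The set $\emptyset$ is best. Since $Q=Q\sd\emptyset\sd\emptyset\sd\emptyset$, each stored set is a candidate in the next round. Thus a best set with at most ten terminals is stored as soon as it is a candidate, and it is never replaced.

If $|C|=2$, then $C\setminus\{e_0\}$ is a single matching edge. It is closed, hence best, and it is a candidate in the first round.

Otherwise $|C|\ge4$. Split the whole tree recursively as in Lemma~\ref{balance}. For each piece $\T$ that occurs, $Q(\T)$ is best and has at most ten terminals, by Lemmas~\ref{mainlem} and~\ref{piece}. By Lemma~\ref{split}, it is a candidate once the sets of its children are stored. By induction, a piece at height $h\ge1$ in the recursion has its set stored after $h$ rounds. The whole tree has height at most $2\lfloor\log_2n\rfloor+2$.
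\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
{\it Correctness.} All stored sets are admissible, so an output of Step 3 is a lighter perfect matching. If $M$ is not of minimum weight, Step 3 produces an output, by Lemmas~\ref{critical}(a) and~\ref{found}.

Suppose $M$ has minimum weight. If $G-s-t$ has a perfect matching, then by Lemmas~\ref{critical}(b) and~\ref{found} the cheapest admissible set with terminals $s,t$ is stored. It gives a minimum weight perfect matching of $G-s-t$. If $G-s-t$ has no perfect matching, no such set can be stored.

{\it Running time.} There are $O(n^{11})$ cells, hence polynomially many candidates. A round consists of taking symmetric differences, counting degrees, adding up weights and selecting minima. Each of these is in $NC^1$, and there are $O(\log n)$ rounds.
\end{proof}

We have made no attempt to reduce the degree of the polynomial.

\section{Applications}\label{sec:app}

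We recall the Gallai--Edmonds theorem~\cite[Theorem 3.2.1]{LP86}. Let $D$ be the set of vertices missed by some maximum matching. Let $A$ be the set of their neighbours outside $D$, and let $R$ be the remaining vertices. Every component $K$ of the subgraph induced by $D$ is {\em factor-critical}: $K-v$ has a perfect matching for each $v\in K$. Every maximum matching $M$ matches $R$ within itself, matches $A$ into distinct components, and matches all but one vertex of each component within that component. Also, $D$ is the set of ends of alternating paths of even length that start at an exposed vertex.

\begin{proof}[Proof of Corollary~\ref{augment}]
Write $V(M)$ for the set of covered vertices. For two exposed vertices $r_1,r_2$, take the subgraph induced by $V(M)\cup\{r_1,r_2\}$, and attach new pendant vertices $r_1',r_2'$ to $r_1,r_2$. Together with the pendant edges, $M$ forms a perfect matching. Give its edges weight $0$ and all other edges weight $1$.

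Apply Theorem~\ref{main} to the pair $r_1',r_2'$. The output is $M\sd P$ for a shortest augmenting path $P$ between $r_1$ and $r_2$, if one exists. Do this for all pairs in parallel.

If $M$ is maximum, a covered vertex $v$ is in $D$ exactly when, for some exposed $r$, the subgraph induced by $(V(M)\cup\{r\})\setminus\{v\}$ has a perfect matching. This is decided in the same way, with one pendant vertex $r'$ and the pair $r',v$. The set $D$ determines $A$ and $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{unique}]
We first obtain a candidate, as in~\cite{RV89}. Let $B$ be the Tutte matrix with every variable set to $1$. Suppose $G$ has a unique perfect matching. Then $\Pf B=\pm1$, and $(B^{-1})_{uv}$ is, up to sign, the Pfaffian of $B$ with rows and columns $u,v$ deleted. If $uv$ is an edge, then $G-u-v$ has one perfect matching or none, according as $uv$ is or is not in the unique matching. So that matching equals
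$$
M:=\{uv\in E\mid (B^{-1})_{uv}\ne0\}.
$$

Compute $M$ in $NC^2$~\cite{Ber84}, and reject if $B$ is singular or $M$ is not a perfect matching. Otherwise $M$ is the only perfect matching if and only if $G-s-t$ has no perfect matching for each $st\in E\setminus M$. Theorem~\ref{main}, with zero weights, decides this.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{paths}]
Both reductions are classical; see~\cite[Chapter 29]{Sch03}. We check that each supplies a perfect matching to start from.

(1) Replace each vertex $v$ by an edge $v^1v^2$, and each edge $e=uv$ by an edge $e_ue_v$. These edges have weight $0$ and form $M$. Join $e_u$ to $u^1,u^2$ with weight $w(e)$, and join $e_v$ to $v^1,v^2$ with weight $0$. The edges $e$ for which $e_ue_v$ is not used by a perfect matching form a union of disjoint cycles of the same weight, and every such union arises. So $M$ has minimum weight exactly when there is no negative cycle. Likewise, after deleting $s^1$ and $t^1$, perfect matchings describe an $s$--$t$ path together with disjoint cycles.

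(2) Take two copies of the graph. Let $M$ consist of edges $v^1v^2$ of weight $0$ joining the copies of each vertex $v$. It has minimum weight. An alternating path switches copies at every matching edge. So deleting $s^2,t^2$ gives the shortest odd path, and deleting $s^2,t^1$ gives the shortest even path.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{oddcycles}]
By~\cite{CGGRT}, perfect matchings in bipartite graphs can be found in $NC$. So can maximum matchings, by adding dummy vertices. A maximum matching in the bipartite double cover of $G$ gives a maximum fractional matching of $G$ with values in $\{0,\frac12,1\}$. Its support is a disjoint union of paths and cycles. Taking a maximum matching in each of them loses $\frac12$ per odd cycle and nothing elsewhere. Now apply Corollary~\ref{augment} at most $(\log n)^a$ times.
\end{proof}

\section{The structure of shortest augmenting paths}\label{sec:short}

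From now on $M$ is a matching that is not maximum, and $t\ge1$ is the number of non-matching edges on a shortest augmenting path. Put $\ell(e)=0$ for $e\in M$ and $\ell(e)=2$ otherwise. We describe all shortest augmenting paths by pairs of disjoint paths in an acyclic graph. The construction is Edmonds' primal-dual search, with each closure step carried out by Corollary~\ref{augment}.

\subsection{Dual variables}

At time $\tau=0,1,\dots,t$ we have integers $y_v$ for $v\in V$, a laminar family $\SS$ of odd sets of size at least three, and positive even integers $z_S$ for $S\in\SS$. The {\em slack} of an edge is
$$
\sigma(uv):=\ell(uv)-y_u-y_v+\sum_{S\in\SS:\ u,v\in S}z_S.
$$
An edge is {\em tight} if its slack is zero. For a matching $N$, let $N[S]$ be the set of its edges inside $S$. We call $N$ {\em full} on $S$ if $|N[S]|=(|S|-1)/2$.

Let $G_\tau$ be the graph of tight edges, with the maximal members of $\SS$ contracted. Call a node of $G_\tau$ {\em even} if an alternating path of even length joins it to an exposed node. We maintain three invariants.
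\begin{enumerate}
\item[(i)] All slacks are nonnegative, the edges of $M$ are tight, $M$ is full on every $S\in\SS$, and $y_r=\tau$ for every exposed vertex $r$.
\item[(ii)] For $S\in\SS$ and $v\in S$, the set $S\setminus\{v\}$ has a perfect matching of tight edges that is full on all members of $\SS$ contained in $S$.
\item[(iii)] Every contracted node is even. Every other vertex $v$ with $y_v\ne0$ is even or is matched to an even node.
\end{enumerate}

Let $N$ be a matching that covers $V(M)$ and exactly $j$ further vertices. Sum the definition of $\sigma$ over $N$ and over $M$, and subtract. By (i) we get
\begin{equation}\label{identity}
\ell(N)=j\tau+\sum_{e\in N}\sigma(e)+\sum_{S\in\SS}z_S\Big(\frac{|S|-1}2-|N[S]|\Big).
\end{equation}
All terms on the right are nonnegative.

\begin{lem}\label{duals}
Data satisfying {\rm (i)--(iii)} at times $0,\dots,t$ can be computed in time $O(t\log^2n)$.
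\end{lem}

\begin{proof}
Start with $y=0$ and $\SS=\emptyset$. Suppose the invariants hold at a time $\tau<t$.

The matching induced by $M$ is maximum in $G_\tau$. Otherwise we could augment it and lift the result by (ii) to a matching $N$ of tight edges, full on all of $\SS$, with $j=2$. By \eqref{identity}, $\ell(N)=2\tau$. Then $M\sd N$ would contain an augmenting path with at most $\tau<t$ non-matching edges.

Compute the Gallai--Edmonds decomposition $(D,A,R)$ of $G_\tau$ by Corollary~\ref{augment}. Regard its parts, and the components of $D$, as subsets of $V$. By (iii), all contracted nodes lie in $D$, and $y=0$ on $R$. Now update the data:
\begin{itemize}
\item add $1$ to $y_v$ for $v\in D$, and subtract $1$ from $y_v$ for $v\in A$;
\item for each component $K$ with $|K|>1$, add $2$ to $z_K$, inserting $K$ into $\SS$ if it is new.
\end{itemize}

Slacks do not change inside a component, between $D$ and $A$, or inside $R$. This covers all edges of $M$. Slacks increase inside $A$ and between $A$ and $R$. They drop by $1$ between $D$ and $R$, and by $2$ between distinct components. Edges of the last two kinds were not tight.

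For edges between components we also need a parity argument. By (ii), each member of $\SS$ is connected by tight edges. So each vertex of $D$ is joined to an exposed vertex by tight edges. The ends of a tight edge have $y$-values of equal parity. Hence, before the update, $y_v\equiv\tau\pmod 2$ on $D$, and slacks between components were even. This proves (i), as $M$ is full on each component and all exposed vertices lie in $D$.

Each component is factor-critical in $G_\tau$. Lifting its near-perfect matchings by the old (ii) gives the new (ii).

For (iii), consider an alternating path in $G_\tau$ from an exposed node to an even node. It leaves components by non-matching edges to $A$, and enters them by matching edges from $A$. Its edges stay tight, and it stays alternating when the components are contracted. So every component is an even node of $G_{\tau+1}$, and every vertex of $A$ is matched to one.
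\end{proof}

\subsection{Bridges and linkages}

Let $(D,A,R)$ be the decomposition used in the last update, from time $t-1$ to time $t$. From now on, tightness refers to time $t$.

Each component $K$ of $D$ has one vertex $b(K)$ that is not matched inside $K$. Call $K$ a {\em root} if $b(K)$ is exposed. Otherwise $b(K)$ is matched to a vertex $a(K)\in A$. Form a directed multigraph on the components, with an arc $K\to K'$ for each tight non-matching edge from $a(K)$ to $K'$.

A {\em bridge} between distinct components $K,K'$ is either a tight edge between them, or a path of three tight edges from $K$ to $K'$ whose {\em middle edge} is a matching edge inside $R$. A {\em linkage} is a bridge together with two disjoint directed paths from its two components to roots. The {\em labels} of a linkage are the components on these two paths, and the middle edge if there is one.

\begin{lem}\label{linkage}
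The directed graph on the components is acyclic. Moreover:
\begin{enumerate}
\item[{\rm (a)}] Each linkage has at most $t+1$ labels, and can be converted in $NC^2$ into a shortest augmenting path. Linkages with disjoint label sets give vertex-disjoint paths.
\item[{\rm (b)}] Each shortest augmenting path $P$ has an associated linkage. If this linkage shares a label with another linkage, then $P$ meets the path obtained from the other linkage in {\rm (a)}.
\end{enumerate}
\end{lem}

\begin{proof}
Given a linkage, modify $M$ as follows. Remove the edges $a(K)b(K)$ of its non-root components, and remove its middle edge. Add the non-matching edges of its arcs and its bridge. Each of its components $K$ now receives one new edge, at a vertex $v_K$. Replace $M[K]$ by a perfect matching of $K-v_K$.

If we use the matchings provided by (ii), the result $N$ consists of tight edges and is full on $\SS$. So $\ell(N)=2t$ by \eqref{identity}.

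The same operation along a directed cycle would give a matching with $j=0$ and $\ell(N)=0$ that contains a non-matching edge. This is impossible, which proves acyclicity.

(a) Instead of the matchings from (ii), use perfect matchings of $K-v_K$ of minimum $\ell$-weight. Theorem~\ref{main} finds them, after we attach a pendant vertex to $b(K)$. Now $\ell(N)\le2t$. So $M\sd N$ contains an augmenting path with at most $t$ non-matching edges, and must equal a shortest one.

Every arc contributes one non-matching edge to this path, and the bridge contributes one, or two if it has a middle edge. Hence there are at most $t+1$ labels. The path lies within the components $K$ of the linkage, their vertices $a(K)$, and the middle edge. This gives the disjointness claim. Note also that the path contains the middle edge, and contains $b(K)$ for each of these components.

(b) Put $N=M\sd P$. Since $\ell(N)=2t$, identity \eqref{identity} shows that $N$ consists of tight edges and is full on every component. So $P$ has at most one non-matching edge in $\delta(K)$ for each component $K$.

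After the last update, edges inside $A$ and edges between $A$ and $R$ have positive slack. Non-matching edges inside $R$ have slack $2$. Hence every non-matching edge of $P$ has an end in $D$.

Follow $P$ from one end. It starts in a root and leaves by a non-matching edge. Whenever such an edge leads to $A$, the next edge leads to the vertex $b(K)$ of a new component $K$, and $P$ leaves $K$ by a non-matching edge. Eventually one of these edges leads to another component or to $R$. In the second case, $P$ continues along a matching edge and then enters a component. So $P$ crosses a bridge.

After the bridge, $P$ enters each component $K$ by a non-matching edge. It then either ends at $b(K)$, or leaves by $b(K)a(K)$ and follows an arc. No component is visited twice, by the bound on its non-matching boundary edges. Thus $P$ defines a linkage. It contains the middle edge and every $b(K)$ of that linkage, which proves the last claim.
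\end{proof}

\section{Many augmenting paths at once}\label{sec:many}

\begin{lem}\label{phase}
A maximal set of vertex-disjoint shortest augmenting paths can be found in time $O(t^2\log^3n)$.
\end{lem}

\begin{proof}
By Lemmas~\ref{duals} and~\ref{linkage}, it suffices to find a maximal set of linkages with pairwise disjoint label sets. We first encode linkages as paths in a single acyclic graph. Then we select linkages in rounds.

{\it The state graph.} Number the components so that the roots come first and every arc leads to a smaller number. A {\em state} is an unordered pair of distinct components. Add a source and a sink, and the following arcs.
\begin{itemize}
\item For each bridge, an arc from the source to its pair of components. It {\em carries} these two components and the middle edge, if any.
\item If $K$ has a larger number than $K'$, then for each arc $K\to K''$ with $K''\ne K'$, an arc from $\{K,K'\}$ to $\{K'',K'\}$. It carries $K''$.
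\item An arc to the sink from each pair of roots.
\end{itemize}
Think of a state as the positions of two tokens. A token leaves a component only when the other token is at a smaller number, so no component is visited twice. Hence source--sink paths correspond bijectively to linkages. Each label of a linkage is carried by exactly one arc of its path.

Let $a\le n^{O(1)}$ be the number of arcs. A source--sink path has at most $t+1$ arcs, so there are $n^{O(t)}$ linkages.

{\it One round.} Call a linkage {\em alive} if it shares no label with the linkages selected so far. The alive linkages are the source--sink paths that remain after we delete all arcs carrying a used label. Suppose there is at least one.

By matrix powering, compute for each arc $\alpha$ the fraction $f(\alpha)$ of alive linkages that use it. This is a flow of value $1$. For a label $x$, let $p_x$ be the fraction of alive linkages containing $x$. It equals the sum of $f(\alpha)$ over the arcs carrying $x$.

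Replace each arc $\alpha$ by $\lfloor2af(\alpha)\rfloor$ copies. At each state, pair as many incoming copies as possible with outgoing copies. The number of unpaired incoming copies is at most the out-degree of the state in the state graph. The number of copies leaving the source is at least $2a$ minus its out-degree. The out-degrees sum to $a$. So following the pairings from the source, by pointer jumping, gives a list $\F$ of at least $a$ alive linkages. Each label $x$ occurs in at most $2ap_x$ members of $\F$.

Select a maximal subfamily of $\F$ with pairwise disjoint label sets. This is a maximal independent set problem of polynomial size, and is in $NC^2$ by Luby's theorem~\cite{Lub86}. Let $X$ be the set of labels used by the subfamily. Every member of $\F$ meets $X$, so
$$
a\le|\F|\le2a\sum_{x\in X}p_x.
$$
The sum $\sum_{x\in X}p_x$ is the average number of labels that an alive linkage has in $X$. It is at least $\frac12$, and each linkage has at most $t+1$ labels. Therefore at least a $\frac1{2(t+1)}$ fraction of the alive linkages meet $X$, and these cease to be alive.

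After $O(t\cdot t\log n)$ rounds, no linkage is alive. Each round takes time $O(\log^2n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sublinear}]
Put $L=\lceil n^{1/4}\rceil$ and start with the empty matching. While there is an augmenting path and $t\le L$, augment along the paths given by Lemma~\ref{phase}. The value of $t$ is supplied by Corollary~\ref{augment}.

Hopcroft and Karp~\cite{HK73} showed that, in any graph, augmenting along a maximal set of disjoint shortest augmenting paths strictly increases the length of a shortest one. So there are at most $L$ such phases. Together they take time $O(L^3\log^3n)$.

Let $M$ be the resulting matching and let $M^*$ be a maximum matching. Then $M\sd M^*$ contains $|M^*|-|M|$ disjoint augmenting paths, each with more than $2L$ vertices. Hence $|M^*|-|M|<n/(2L)$. We perform the remaining augmentations one at a time by Corollary~\ref{augment}, in time $O((n/L)\log^2n)$. The total time is $O(n^{3/4}\log^3n)$.
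\end{proof}

\end{document}
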